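\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bew}{\noindent\underline{Proof.}\ }
\newcommand{\eb}{\phantom{zzz}\hfill{$\square$}\smallskip}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\R}{{\mathbb{R}}}

\begin{document}
\begin{center}
{\Large\bf On the number of Bravais lattices and of maximal finite subgroups of $\GL_n(\Z)$.}
\end{center}
\begin{center}
Claude\\
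Autonomous unpublished manuscript
\end{center}

{\sc Abstract.}
{\small The number of Bravais types of $n$-dimensional lattices and the number of conjugacy classes of maximal finite subgroups of $\GL_n(\Z)$ are both shown to be $2^{n^2/4+O(n\log^2n)}$. The main step is a sharp quantitative form of the Jordan--Zassenhaus theorem: a rational representation of degree $n$ of any finite group contains at most $2^{n^2/4+O(n\log n)}$ isomorphism classes of invariant lattices.}

\section{Introduction}

The automorphism group of a lattice in Euclidean $n$-space, written in a lattice basis, is a finite subgroup of $\GL_n(\Z)$, called a Bravais group. Its conjugacy class is the {\bf Bravais type} of the lattice. Let $b_n$ be the number of Bravais types and $\mu_n$ the number of conjugacy classes of maximal finite subgroups of $\GL_n(\Z)$. Every maximal finite subgroup is a Bravais group, so $\mu_n\le b_n$. Classifications in small dimensions (see \cite{Dade}, \cite{BBNWZ}, \cite{PH}, \cite{OPS}) give
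$$\begin{array}{|c|cccccc|}\hline
n&1&2&3&4&5&6\\ \hline
b_n&1&5&14&64&189&841\\
\mu_n&1&2&4&9&17&39\\ \hline\end{array}$$

The growth of such crystallographic counts was studied by Schwarzenberger \cite{Sch74}, \cite{Sch80}. The centred orthogonal lattices, which correspond to binary codes, already yield $2^{n^2/4-o(n^2)}$ Bravais types. In the other direction, Buser's estimate \cite{Buser} for the number of space groups gives a doubly exponential upper bound. To our knowledge the asymptotic behaviour of $\log b_n$ and $\log\mu_n$ has remained open.

We determine it by counting the invariant lattices in a fixed rational representation. Section \ref{coh} bounds $H^1$ of a lattice in terms of the part that is moved by a subgroup. Section \ref{ext} deduces that two lattices of ranks $m$ and $n$ without one-dimensional constituents can be glued in at most $2^{mn/2}$ ways. Irreducible representations are treated in Section \ref{irr}. One-dimensional constituents need a separate argument, given in Section \ref{all}. The last section completes the proof of the following theorem.

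\begin{theorem}\label{main}
Let $z_n$ be the largest number of $\GL_n(\Z)$-conjugacy classes of finite subgroups of $\GL_n(\Z)$ that lie in a single $\GL_n(\Q)$-conjugacy class. Then
\begin{itemize}
\item $z_n=2^{n^2/4+O(n\log n)}$,
\item $b_n=2^{n^2/4+O(n\log^2n)}$,
\item $\mu_n=2^{n^2/4+O(n\log^2n)}$.
\end{itemize}
\end{theorem}

The classification of finite simple groups enters through the list of simple $\{2,3,5\}$-groups and through a theorem of Jaikin-Zapirain and Pyber quoted in Section \ref{brav}.

\section{Bounds on the first cohomology group.}\label{coh}

Throughout, $G$ is a finite group, lattices are $\Z G$-lattices, logarithms are to the base $2$, and implied constants are absolute. The constituents of a lattice $Y$ are those of the $\Q G$-module $\Q Y$, and those of dimension one are called {\em linear}. We call $Y$ irreducible if $\Q Y$ is. We use two results of Minkowski (see \cite{GL}): a finite subgroup of $\GL_m(\Z)$ embeds into $\GL_m(\F_3)$, and its order divides $(2m)!$.

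Put
$$h_G(Y):=\log|H^1(G,Y)|,\qquad \beta_G(Y):=\rk Y^G+h_G(Y).$$
Both numbers depend only on the image of $G$ in $\GL(Y)$ and are subadditive in short exact sequences of lattices. They may therefore be estimated one constituent at a time. For $K\trianglelefteq G$ the inflation-restriction sequence gives
\begin{equation}\label{infres}
\beta_G(Y)\le\beta_{G/K}(Y^K)+h_K(Y).
\end{equation}
If $Y^G=0$, then $H^1(G,Y)=(\Q Y/Y)^G=:Y^+/Y$. In this case the following hold for $H\le G$.
\begin{itemize}
\item[(R1)] If $Y^H=0$, then $H^1(G,Y)\le H^1(H,Y)$, and this group is killed by $|H|$.
\item[(R2)] If the prime $p$ does not divide $|H|$, then $H^1(G,Y)$ has $p$-rank at most $\rk Y^H$.
\item[(R3)] If an element of the augmentation ideal of $\Z G$ acts on $Y$ as an integer $e$, then $e$ kills $H^1(G,Y)$.
\end{itemize}

\begin{definition}
For a non-trivial irreducible $\Q G$-module $V$ let $c_G(V)$ be the maximum of $h_G(Y)/\dim V$ over the full lattices $Y$ in $V$. We call $V$ and its lattices {\em heavy} if $c_G(V)>1/2$.
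\end{definition}

The determinant of the sublattice moved by an automorphism can be played off against a lower bound for the determinants of all sublattices. In \cite[Section 4]{Nebe} this is done for extremal lattices, with bounds on the Hermite constant. Here the lower bound is semistability in the sense of Stuhler and Grayson \cite{Grayson}.

\begin{lemma}\label{semi}
Let $V$ be a non-trivial irreducible $\Q G$-module of dimension $m$, with a $G$-invariant Euclidean norm.
\begin{itemize}
\item[(a)] Let $Y\le Y'$ be full lattices in $V$. If $\gamma\in\Z G$ is non-zero on $V$ and $\gamma Y'\le Y$, then $[Y':Y]\le\|\gamma\|^m$, where $\|\gamma\|$ is the operator norm.
\item[(b)] If $H\le G$ acts non-trivially on $V$, then $c_G(V)$ is at most the mean of $c_H(W)$ over the non-trivial constituents $W$ of $V|_H$, weighted by their dimensions.
\end{itemize}
\end{lemma}

\bew
Write $\vol$ for the covolume of a discrete group in its span. The canonical filtration of an invariant lattice $L$ is $G$-invariant, hence trivial. So every subgroup of $L$ of rank $r$ has covolume at least $\vol(L)^{r/m}$. Applying this to the kernel of an orthogonal projection $\pi$ of rank $r$ along a rational subspace gives $\vol(\pi L)\le\vol(L)^{r/m}$.

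For (a) let $r$ be the rank of $\gamma$. Then $\vol(Y)^{r/m}\le\vol(\gamma Y')\le\|\gamma\|^r\vol(Y')^{r/m}$.

For (b) let $\pi$ be the projection along $V^H$, let $r$ be its rank and put $Y_1:=Y\cap\pi V$. For $x\in H$ we have $(x-1)\pi Y^+=(x-1)Y^+\le Y_1$. Hence $\pi Y^+/Y_1\le H^1(H,Y_1)$ and
$$[Y^+:Y]^{r/m}\le\vol(Y_1)/\vol(\pi Y^+)\le|H^1(H,Y_1)|.$$
Now use subadditivity.
\eb

For a cyclic group acting on $\Q(\zeta_d)$ one has $c=\log\Phi_d(1)/\varphi(d)$, where $\Phi_d$ is the cyclotomic polynomial:
$$\begin{array}{|c|c|c|c|c|c|c|c|}\hline
d&2&3&4&5&6&8&\mbox{prime}\ge7\\ \hline
c&1&\log\sqrt3<0.793&1/2&\frac14\log5<0.581&0&1/4&<0.468\\ \hline\end{array}$$
By Lemma \ref{semi} (b), $c_G(V)\le\frac{\log\ell}{\ell-1}$ for every prime $\ell$ dividing the order of the image of $G$. In particular all lattices satisfy
\begin{equation}\label{crude}
\beta_G(Y)\le\rk Y,\quad\mbox{and hence, by (\ref{infres}),}\quad\beta_G(Y)\le\beta_K(Y)\ \mbox{ for }K\trianglelefteq G.
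\end{equation}

We say that $K$ is {\em diagonal} on $V$ if it acts as a group of exponent at most $2$. If $V$ is irreducible and $K$ is normal, then by Clifford's theorem either $K$ is diagonal on $V$ or $V|_K$ has no linear constituent.

\begin{lemma}\label{diag}
Let $V$ be irreducible and not linear, and let $K\trianglelefteq G$ have prime index $\ell$ and be diagonal on $V$.
\begin{itemize}
\item[(a)] If $\ell=2$, then every full lattice in $V$ is induced from a lattice of rank one of a subgroup of index $2$, and $c_G(V)\le1/2$.
\item[(b)] If $\ell$ is odd and $K$ acts by scalars, then $V$ is $\Q(\zeta_\ell)$, possibly twisted by a sign character.
\item[(c)] If $\ell\in\{3,5\}$ and $K$ does not act by scalars, then $\dim V=\ell$ and $c_G(V)\le2/\ell$.
\end{itemize}
\end{lemma}

\bew
The module $V$ is a quotient of a module induced from a linear $\Q K$-module, so $\dim V\le\ell$. In (a) the image of $G$ is cyclic of order $4$ or dihedral of order $8$. The invariant lattices are therefore square lattices, which are induced, and the bound follows from Shapiro's lemma. Part (b) is clear.

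In (c) the image of $G$ is generated by a cyclic shift $g$ of $\ell$ coordinates and a non-scalar $g$-invariant group of sign changes. As $2$ is a primitive root modulo $\ell$, this group contains an element $z$ with exactly two entries $-1$. By (R1) and (R2), $H^1$ is a cyclic $2$-group. By (R3) it is killed by $\sum_{i=1}^{\ell}(1-g^izg^{-i})=4$.
\eb

\begin{prop}\label{single}
Let $V$ be irreducible and not linear. Then $c_G(V)\le2/3$, unless $\dim V=2$ and $G$ acts as $C_3$ or $S_3$. In all cases $c_G(V)\le\log\sqrt3$.
\end{prop}

\bew
We use induction on $|G|$ and assume that $V$ is faithful, of dimension $m$. By the table we may assume that $G$ is a $\{2,3\}$-group. It is then solvable and has a normal subgroup $K$ of index $\ell\in\{2,3\}$. If $K$ is diagonal, Lemma \ref{diag} applies. Otherwise induction and Lemma \ref{semi} (b) leave only the case where $K$ acts on each of its constituents as $C_3$ or $S_3$.

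In that case $m\le2\ell\le6$, the Sylow $3$-subgroup $A$ of $K$ is normal in $G$, $V^A=0$ and $C_K(A)=A$. For a full lattice $Y$ the group $Y^+/Y$ is a $3$-group of order at most $3^{m/2}$. If $m=2$, then either $G$ is $C_3$ or $S_3$, or $-1\in G$ and $Y^+=Y$. For $m=4,6$ we have $3^{m/2-1}<2^{2m/3}$, so it remains to exclude $[Y^+:Y]=3^{m/2}$.

Assume this equality, and let $z\in G$ have order $3$ and no non-zero fixed vector. Then $Y=(1-z)Y^+$, so the elements of $C_G(z)$ are congruent to $1$ modulo $1-z$ on $Y^+$. Their cubes and commutators are congruent to $1$ modulo $3$. Therefore
\begin{equation}\label{cent}
C_G(z)\mbox{ is an elementary abelian $3$-group.}
\end{equation}
The centre of a Sylow $3$-subgroup $P$ contains such an element $z$. Indeed, either $V|_P$ is irreducible, or it is a sum of at most three planes, whose kernels cannot cover $P$. So $P$ is elementary abelian. It is normal, because $P=A$ if $\ell=2$ and $P=C_G(A)$ if $\ell=3$.

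The $2$-group $G/P$ is transitive on the isotypic components of $V|_P$, so there are one or two of them. If there is one, then $|P|=3$ and (\ref{cent}) gives $|G|\le6$, which is absurd. So $m=4$, $P\cong C_3^2$, and a $2$-element $x$ interchanges the two planes. If $x^2=1$, choose $a\in P$ trivial on exactly one plane. Then $x$ centralises $z=a\,xax$, contrary to (\ref{cent}). If $x$ has order $4$ or $8$, then Lemma \ref{semi} (b) for $\langle x\rangle$ gives $c_G(V)\le3/4<\log\sqrt3$, again a contradiction.
\eb

\section{Gluing lattices without linear constituents.}\label{ext}

In this section $M$ and $N$ are lattices of ranks $m$ and $n$. Put $Y:=\Hom_\Z(M,N)$, $y:=mn$ and
$$\beta:=\beta_G(Y)=\rk\Hom_G(M,N)+\log|\Ext^1_G(M,N)|.$$

\begin{theorem}\label{pair}
If $M$ and $N$ have no linear constituent, then $\beta\le y/2$. If moreover both are irreducible and heavy, then $\beta\le4y/9$, unless $G$ acts on $M\oplus N$ as a group of order $3$.
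\end{theorem}

\subsection{Three simple groups}

The non-abelian simple $\{2,3,5\}$-groups are $\Alt_5$, $\Alt_6$ and $U_4(2)$ (see \cite{Herzog}, \cite{ATLAS}). Let $S$ be one of them. For an element $g$ of order $5$ and a rational representation $W$ put $\tau(W):=\tr(g|W)/\dim W$. Then $\tau(W)\ge-1/4$ and $\dim W^g=\frac{1+4\tau(W)}5\dim W$. The tables in \cite{ATLAS} show the following two facts, which also hold for $S=C_5$.
\begin{itemize}
\item[(F1)] A non-trivial transitive $S$-set has at least $5$ points, and $g$ fixes at most $1/6$ of them.
\item[(F2)] $\tau(W)\le1/6$ for all non-trivial irreducible rational representations of $S$ and, for non-abelian $S$, of the double cover $2.S$.
\end{itemize}

\begin{lemma}\label{three}
Theorem \ref{pair} holds for irreducible $M,N$ if $G$ is one of these three groups or its double cover.
\end{lemma}

\bew
If the centre acts as $-1$ on a lattice $X$, then $h_G(X)\le\rk X^g$ by (R1) and (R2). So the faithful irreducible representations of $2.S$ have $c\le1/3$ and are not heavy. If the centre acts as $-1$ on $Y$, then $\tau(\Q Y)\le1/16$ and $\beta\le y/4$. We may therefore assume that $Y$ is an $S$-lattice. We name constituents by their dimensions.

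\smallskip\noindent
{\boldmath$S=U_4(2)$:} The maximal subgroup $2^4{:}\Alt_5$ contains $H=E{:}\langle g\rangle$, where $g$ acts fixed point freely on $E=2^4$. The group $E$ contains five involutions of class $2A$ and ten of class $2B$. The character table gives $\dim W^E\le\frac13\dim W$ for all non-trivial irreducible $W$. Lemmas \ref{semi} (b) and \ref{diag} (c) yield $c_S(W)\le\frac23\cdot\frac25+\frac13\cdot0.581<0.461$, so no lattice is heavy. The non-trivial irreducible characters of $2.S$ have degree at least $4$, whence $\rk Y^G\le y/16$. Thus $\beta/y\le0.461+0.539/16<1/2$.

\smallskip\noindent
{\boldmath$S=\Alt_6$:} Let $H=3^2{:}4$. For an irreducible $H$-lattice of rank $4$ the group $H^1$ is a cyclic $3$-group by (R1) and (R2). One class of four elements of order $3$ has class sum acting as $1$, so $|H^1|\le3$ by (R3). The non-trivial rational irreducible representations of $S$ restrict to $H$ as
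$$5=\mathrm{sign}+4,\qquad9=1+4+4,\qquad10=\Q(i)+4+4,\qquad16=4+4+4+4.$$
So $c_S\le\frac15\log6<0.517$ for the two representations of degree $5$, and $c_S<0.417$ for the others. More precisely $|H^1|\le6$, $3^{9/4}$, $18$, $81$ in the four degrees. By the character table, constituents of degree $5$ make up less than $2/5$ of any product of two non-trivial irreducible characters of $2.S$. Again $\rk Y^G\le y/16$, and so
$$\beta/y\le0.417+0.1\cdot0.4+0.583/16<1/2.$$
If $M$ and $N$ are heavy, then $m=n=5$ and $Y$ is projective at $5$. Moreover $\Q Y=1+5+9+10$ or $9+16$. Hence $\beta\le1+\log(6\cdot9\cdot18)<11<4y/9$.

\smallskip\noindent
{\boldmath$S=\Alt_5$:} The non-trivial rational irreducible characters are $\chi_4,\chi_5,\chi_6$. For $\chi_4$ the order of $H^1$ divides $5$. For $\chi_5$ it is at most $5^{5/4}<8$, and it is prime to $5$ because $\Alt_4$ has no fixed vector. So it is at most $6$, with $2$-part at most $4$. For $\chi_6$ neither $C_2^2$ nor the dihedral group of order $10$ has a fixed vector, so the order divides $4$ by (R1) and (R2).

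The Galois orbit sums of the faithful characters of $2.S$ are $\psi_4$ (the sum of the two characters of degree $2$), $\psi_4'$ and $\psi_6$. The $5$-part of $H^1(G,Y)$ vanishes if $g$ has no fixed vector on $M\oplus N$, since extensions of $\Z[\zeta_5]$-lattices split. It also vanishes if one factor is $\chi_5$, and the $3$-part vanishes if one factor is $\chi_6$, since $Y$ is then projective at that prime. This gives the following bounds. Schur indices multiply the last two columns by the same factor.
$$\begin{array}{|l|cccc|c|r|r|}\hline
\mbox{product}&1&\chi_4&\chi_5&\chi_6&\mbox{prime omitted}&\beta\le&y\\ \hline
\chi_4\chi_4,\ \psi_4'\psi_4'&1&1&1&1&5&5.6&16\\
\chi_4\chi_5&0&1&2&1&5&7.2&20\\
\chi_5\chi_5&1&2&2&1&5&8.2&25\\
\chi_4\chi_6,\ \psi_4\psi_6,\ \psi_4'\psi_6&0&2&2&1&&11.9&24\\
\chi_5\chi_6&0&2&2&2&&13.9&30\\
\chi_6\chi_6&2&2&4&1&3&16.7&36\\
\psi_4\psi_4&2&2&0&1&5&4.0&16\\
\psi_4\psi_4'&0&0&2&1&&7.2&16\\
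\psi_6\psi_6&1&2&3&2&&17.5&36\\ \hline\end{array}$$
Always $\beta\le y/2$. Two heavy lattices can only occur in the first three rows, where $\beta\le4y/9$.
\eb

\subsection{Proof of Theorem \ref{pair}}

We use induction on $|G|$. We may assume that $M$ and $N$ are irreducible and that $G$ is faithful on $M\oplus N$. Passing from $(M,N)$ to the dual pair $(N^*,M^*)$ does not change $Y$, so the roles of $M$ and $N$ may be interchanged.

\smallskip\noindent
{\bf (A)} {\em Some maximal normal subgroup $K$ is diagonal on neither $M$ nor $N$.}

Then $\beta\le\beta_K(Y)\le y/2$ by (\ref{crude}) and induction. Let $M$ and $N$ be heavy. By Lemma \ref{semi} (b) their $K$-constituents are heavy too. Induction gives $\beta\le4y/9$ unless $K$ acts on each of them as $C_3$. In that case $K$ is an elementary abelian $3$-group. For two irreducible $K$-lattices of rank $2$ with the same kernel, $\Hom_K$ has rank $2$ and $\Ext^1_K=0$. If the kernels differ, then $\Hom_K=0$ and $|\Ext^1_K|=3$. So $h_K(Y)\le\frac{\log3}4(y-2\rk Y^K)$.

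Suppose that $|G/K|>2$. The non-trivial constituents of $Y^K$ have $c\le\log\sqrt3$, and (\ref{infres}) gives
$$\beta\le\tfrac{\log3}4\,y+(1-\log\sqrt3)\rk Y^G.$$
If $Y^G\ne0$, then $\Q M\cong\Q N$ and $y/\rk Y^G$ is the dimension of the simple algebra spanned by $G$. Now $G$ has a proper non-trivial normal $3$-subgroup and no subgroup of index $2$. So this algebra is neither a field of degree at most $4$ nor a (possibly split) quaternion algebra over $\Q$. Hence $\rk Y^G\le y/6$ and $\beta<0.432\,y$.

Suppose that $G=K{:}\langle x\rangle$ with $x^2=1$, so that $m,n\le4$. If $m=4$, then $x$ interchanges two planes with different kernels. For suitable $a\in K$ the element $(a\,xax)x$ has eigenvalues $\pm\zeta_3^{\pm1}$ on $M$, and $M$ is not heavy. So $m=n=2$. We may assume that the two kernels in $K$ agree, as otherwise $\beta\le\log3$. Then $|G|=6$. The faithful representation of $C_6$ is not heavy, so $G\cong S_3$. Here $x$ acts on $Y^K\cong\Z[\zeta_3]$ as a reflection. So $Y^K$ is a free $\Z\langle x\rangle$-module and $\beta=1$.

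\smallskip
From now on every maximal normal subgroup is diagonal on $M$ or on $N$.

\smallskip\noindent
{\bf (B)} {\em $G$ has a subgroup of index $2$.}

By Lemma \ref{diag} (a) one of the lattices, say $M$, has rank $2$, is induced and is not heavy. Shapiro's lemma and (\ref{crude}) give $\beta\le n=y/2$.

\smallskip
So assume that $G$ has no subgroup of index $2$. Fix a maximal normal subgroup $K$ and put $S:=G/K$. Choose the notation so that $K$ is diagonal on $M$ and, if possible, not scalar on $M$. Let $G_M$ be the image of $G$ in $\GL(M)$. It is an extension of an elementary abelian $2$-group by $S$.

\smallskip\noindent
{\bf (C)} {\em $S=C_\ell$ and $K$ is scalar on $M$.}

Then $G_M=S$, and $M$ is locally isomorphic to $\Z S/(\Z S)^S$. As $N^G=0$, the long exact sequence and Shapiro's lemma give $\beta\le\beta_K(N)$. For $\ell\ge5$ this is at most $n\le y/4$. Let $\ell=3$. If $K$ is not diagonal on $N$, then Proposition \ref{single} gives $\beta\le n\log\sqrt3<0.4\,y$. Otherwise $K$ is scalar on $N$ too. Then $G=C_3$ and $\beta=2=y/2$, which is the exception in the theorem.

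\smallskip\noindent
{\bf (D)} {\em A prime $\ell\ge7$ divides $|S|$, and we are not in case (C).}

Then $M$ is not heavy. Let $G_0$ be generated by the $\ell$-elements of $G$. It maps onto $G_M$, since $G$ has no non-trivial $2$-group as a quotient. The character of $M$ is a multiple of the sum of $d$ Galois conjugate characters of degree $f$, and $df\ge\ell-1\ge6$. The list of finite subgroups of $\PGL_2(\mathbb C)$ shows that $f\ge3$. Hence $\rk Y^{G_0}\le y/(df^2)\le y/18$. All constituents of $Y/Y^{G_0}$ have $c<0.468$. So $\beta/y\le\frac1{18}+\frac{17}{18}\cdot0.468<\frac12$.

\smallskip
In the remaining cases, either $S\in\{C_3,C_5\}$ and $K$ is not scalar on $M$, or $S$ is one of the three simple groups above and $G_M$ is perfect. For $S\ne C_3$ fix $g\in G_M$ of order $5$. If $K$ is not scalar on an irreducible $\Q G_M$-module $W$, then $S$ is transitive on the eigenspaces of $K$, and (F1) gives $-1/24\le\tau(W)\le1/6$. With (F2) we obtain $\tau(W)\le1/6$ and $\dim W^g\le\frac13\dim W$ for all non-trivial irreducible $W$.

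\smallskip\noindent
{\bf (E)} {\em The kernel $G_1$ of $G$ on $M$ is non-trivial.}

Then $N^{G_1}=0$ and $2^\beta=|\Hom_G(M,F)|$, where $F:=(\Q N/N)^{G_1}$ has order at most $2^n$ by (\ref{crude}). We claim that $|\Hom_G(M,E)|\le|E|^{m/3}$ for every simple $\F_pG_M$-module $E$. This gives $\beta\le y/3$.

If $S$ is cyclic, then $m\ge3$ and $M/pM$ has no repeated composition factor, so the claim holds. Let $G_M$ be perfect. A non-trivial $E$ has dimension at least $2$ over its endomorphism field, which gives the bound $|E|^{m/4}$. For $E=\F_p$ the group in question is the $p$-torsion of $H^1(G,M^*)$. For $p\ne5$ its rank is at most $m/3$ by (R2). For $p=5$ it is at most $m/4$, since $|H^1(G,M^*)|\le5^{m/4}$.

\smallskip
So assume that $G=G_M$.

\smallskip\noindent
{\bf (F)} {\em $S=C_3$.}

Then $G=\Alt_4$, $K=C_2^2$, and $M$ is one of the three cubic lattices. If $M$ or $N$ is the primitive cubic lattice, which is induced from $K$, then $\beta\le y/3$. The other two cubic lattices restrict to the augmentation ideal of $\Z K$ and to its dual. Since $Y$ is projective at $3$, we have $H^1(G,Y)=H^1(K,Y)^S$. If $N=\Z[\zeta_3]$, this group embeds into $H^1(K,M^*)$, which has order $4$. If $n=3$, then $H^1(K,Y)$ is a Tate group $\hat H^j(K,\Z)$ with $j\in\{-1,1,3\}$, of order at most $2$. In both cases $\beta\le2\le y/3$.

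\smallskip\noindent
{\bf (G)} {\em $5$ divides $|S|$.}

If $K$ is scalar on $M$, then Lemma \ref{three} applies. Otherwise let $H:=K\langle g\rangle$ and $\lambda(X):=\frac15(2\rk X+3\tr(g|X))$. By Lemma \ref{diag}, every irreducible $H$-lattice $X$ with $X^K=0$ satisfies $h_H(X)\le\lambda(X)$. Hence $h_G(X)\le\lambda(X)$ for all $G$-lattices with $X^K=0$. In particular $c_G(\Q M)\le\frac15(2+\frac36)=\frac12$, and $M$ is not heavy.

We apply this inequality to $Y/Y^K$. An irreducible subquotient $X$ of $Y^K$ satisfies $\beta_G(X)\le\lambda(X)+0.331\rk X$. This is clear if $X$ is trivial, and otherwise $c<0.581$ and $\lambda(X)\ge\frac14\rk X$. Finally $\rk Y^K\le y/5$ by (F1), and $\tau(\Q Y)=\tau(\Q M)\tau(\Q N)\le1/36$. Therefore
$$\beta/y\le\tfrac25+\tfrac35\cdot\tfrac1{36}+\tfrac{0.331}5<\tfrac12.$$
This proves Theorem \ref{pair}.
\eb

\section{Lattices in an irreducible representation.}\label{irr}

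\begin{prop}\label{irred}
There is an absolute constant $C$ such that an irreducible $\Q G$-module $V$ of dimension $m$ contains at most $C\,2^{m^2/6}$ isomorphism classes of full lattices.
\end{prop}

\bew
We may assume that $V$ is faithful and, by the Jordan--Zassenhaus theorem, that $m$ is large. We build a given lattice $L$ by adjoining generators, using the following observation twice. If $[L:L']\le2^u$, then after adjoining at most $u/\log B$ elements to $L'$, all cyclic submodules of the quotient have order at most $B$.

\smallskip\noindent
{\bf (A)} Fix an invariant inner product on $\R V$ and rescale $L$ to covolume $1$. By Minkowski's convex body theorem there are non-zero vectors $v\in L$ and $w\in L^{\#}$, the dual lattice, of length at most $\sqrt m$. The lattice $L_0:=\Z Gv$ has index at most $m^{m/2}$ in $L$, and every coset contains a vector of length at most $m^{3/2}$.

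The map $x\mapsto(g\mapsto(gx,w))$ embeds $L$ equivariantly into the module of integer valued functions on $G$. Let $\Psi$ be the set of all integer valued functions $g\mapsto(gx',w')$ with $x',w'\in\R V$ of length at most $m^{3/2}$. Two such functions agree if their parameters $x'$ and $w'$ each differ by less than $\frac12m^{-3/2}$. So $|\Psi|\le2^{O(m\log m)}$. The set $\Psi$ does not depend on $L$. It contains the image of $v$ and representatives for all cosets of $L_0$.

\smallskip\noindent
{\bf (B)} Let $s:=\lceil\log^3m\rceil$ and fix $g_1,\dots,g_s\in G$ that are linearly independent on $V$. Adjoin $O(m/\log^2m)$ elements to $L_0$ so that the cyclic submodules of the quotient $F$ have order at most $2^{s-1}$.

For $x\in F$, two independent random subset sums of the $g_i$ agree on $x$ with probability at least $2^{1-s}$. They are equal with probability $2^{-s}$. Hence some non-zero $\gamma=\sum\epsilon_ig_i$ with $\epsilon_i\in\{0,\pm1\}$ kills at least a proportion $2^{-s}$ of $F$, so that $|\gamma F|\le2^s$. Adjoining at most $s$ further elements we reach a lattice $L_1$ with $\gamma L\le L_1$.

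All generators may be taken from $\Psi$, so there are $2^{O(m^2/\log m)}$ possibilities for $(L_1,\gamma)$. By Lemma \ref{semi} (a) there is a largest $G$-lattice $L'\ge L_1$ with $\gamma L'\le L_1$. It contains $L$, and $[L':L_1]\le s^m$.

\smallskip\noindent
{\bf (C)} Adjoin $O(m\log s/\log m)$ elements to $L_1$ so that the cyclic submodules of the new quotient $F$ have order less than $m$. The stabiliser of any $x\in F$ then has index less than $m$. It does not have exponent at most $2$, for otherwise $V$ would be a quotient of an induced module of dimension less than $m$. By a classical fact, at least a quarter of its elements $g$ therefore satisfy $g^2\ne1$.

Double counting gives $g\in G$ with $g^2\ne1$ and $|(g-1)F|\le4m$. Adjoining at most $\log(4m)$ further elements we reach $L_2$ with $(g-1)L\le L_2$. Each element adjoined in this step is chosen from $L'/L_1$, and $|G|\le(2m)!$. So there are $2^{o(m^2)}$ possibilities for $(L_2,g)$.

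\smallskip\noindent
{\bf (D)} The normal closure $K$ of $g$ acts trivially on $L/L_2$ and is not diagonal on $V$. So $L/L_2$ is a subgroup of $H^1(K,L_2)$, which has order at most $3^{m/2}$ by Proposition \ref{single}.

An abelian group of order $p^k$ has at most as many subgroups as $\F_p^k$, hence fewer than $8p^{k^2/4}$. So an abelian group of order $2^u$, with $u$ real, has at most $2^{u^2/4+3u}$ subgroups. The proposition follows because $(\log\sqrt3)^2/4<0.158<1/6$.
\eb

\section{Lattices in an arbitrary representation.}\label{all}

\subsection{Linear and hexagonal constituents}

Call an irreducible module {\em hexagonal} if it has dimension $2$ and the image of $G$ has order divisible by $3$. A {\em block} is an isotypic lattice of linear or hexagonal type. The ring $\Z G$ acts on a block as a hereditary order. So a block is a direct sum of irreducible lattices, of at most two isomorphism types. We fix such a decomposition for each block.

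The lattices in $\Q X\oplus\Q Z$ that meet $\Q X$ in $X$ and project onto $Z$ correspond bijectively to the {\em glue maps} in $\Hom_G(Z,\Q X/X)$. If $X$ and $Z$ have no common constituent, this group is $\Ext^1_G(Z,X)$.

\begin{lemma}\label{induced}
Let $P_0$ and $Q_0$ be irreducible lattices of different rational types, one linear and the other linear or hexagonal. Then $\Ext^1_G(Q_0,P_0)$ has order $2$ if both are linear, and order $1$ or $3$ otherwise. A non-split extension $N$ is induced from a lattice of rank one. Consequently $\Ext^1_G(N,X)$ and $\Ext^1_G(X,N)$ have order at most $2^{\rk X}$ for every lattice $X$.
\end{lemma}

\bew
If both are linear, then $N\cong\{(a,b)\in\Z^2\mid a\equiv b\bmod2\}$. The group permutes the basis $(1,1),(1,-1)$ transitively up to sign.

Otherwise we may dualise and twist by a sign character, so that $Q_0$ is trivial and $P_0$ is hexagonal. By (R1) the extension group lies in a group of order $3$. It is non-zero only if $P_0$ is the root lattice $A_2$ with $G$ acting through its Weyl group. Then $N$ is the transitive permutation lattice $\Z^3$. The last assertion follows from Shapiro's lemma and (\ref{crude}).
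\eb

Let $A$ be a lattice of rank $a$ without linear or hexagonal constituents. Put
$$\delta(A):=\max\Big(0,\ \max_\chi h_G(A\otimes\chi)-\frac a2\Big),$$
where $\chi$ runs through the homomorphisms $G\to\{\pm1\}$. Let $B_1,\dots,B_k$ be blocks of distinct types, in any order. Denote by $f(A;B_1,\dots,B_k)$ the number of lattices in $\Q A\oplus\Q B_1\oplus\dots\oplus\Q B_k$ whose successive factors, for the flag of partial sums, are exactly $A,B_1,\dots,B_k$.

The next proof removes a glued pair of constituents at each step. This is analogous to the usual induction for Mantel's bound $n^2/4$ on the number of edges of a triangle-free graph.

\begin{prop}\label{peel}
If the total rank is $n$, then $f(A;B_1,\dots,B_k)\le(4n)^{n-a}\,2^{E(n)}$, where $E(n):=\frac14(n^2-a^2)+\delta(A)^2$.
\end{prop}

\bew
We use induction on $n-a$, the case $n=a$ being trivial. If some linear block has rank $t\ge n/\sqrt2$, then (\ref{crude}), applied to all pairs of factors, gives $\log f\le\frac12(n^2-t^2-a^2)\le E(n)$. So assume that all linear blocks have rank less than $n/\sqrt2$. We divide the lattices $L$ into two classes.

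\smallskip\noindent
{\bf (A)} {\em Every linear block is a direct summand of $L/A$.}

Then $L/A=H\oplus B$, where $B$ is the sum of the linear blocks, of rank $t$, and $H$ has rank $u$ and hexagonal factors. By Theorem \ref{pair} there are at most $2^{au/2+u^2/4}$ possibilities for the preimage of $H$ in $L$. The glue map of $B$ takes values in $\Q A/A$, which leaves at most $2^{t(a/2+\delta(A))}$ choices. Since $t\delta(A)\le t^2/4+\delta(A)^2$, this class has at most $2^{E(n)}$ members.

\smallskip\noindent
{\bf (B)} {\em Some linear block $B_j$ is not a direct summand of $L/A$.}

The lattice $B_j$ lies between the intersection of $L/A$ with $\Q B_j$ and the projection of $L/A$ to $\Q B_j$, and it differs from one of them. Suppose that it differs from the intersection. Take the largest $i<j$ such that $B_j$ does not split off the subquotient with factors $B_i,\dots,B_j$. We can then move $B_j$ to the position just after $B_i$ without changing any factor of $L$, and the subquotient with factors $B_i,B_j$ is non-split. In the other case we move $B_j$ upwards in the same way.

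So after a reordering there are adjacent blocks $P,Q$, at least one of them linear, with a non-zero glue map $Q\to\Q P/P$. Choose irreducible summands in the fixed decompositions, $P=P'\oplus P_0$ and $Q=Q_0\oplus Q'$, such that the component $Q_0\to\Q P_0/P_0$ is non-zero. Refine the flag to
$$\underbrace{A,\dots,P'}_{X},\ \underbrace{P_0,Q_0}_{N},\ \underbrace{Q',\dots}_{Z}\ ,$$
where $X,N,Z$ denote the resulting subquotients of $L$. The lattice $N$ is non-split of rank $r\in\{2,3\}$. There are at most $2n^2$ choices for the reordering, the two summands and $N$.

Fix these choices, as well as $X$ and $Z$. Write $X/X_0=P'$ and $Z/Q'=Z_0$. The sublattice of $L$ with factors $X,N$ is given by a glue map $N\to\Q X/X$. Its composite with the projection to $\Q P'/P'$ vanishes on $P_0$. So there are at most
$$|\Ext^1_G(N,X_0)|\cdot|\Ext^1_G(Q_0,P')|$$
possibilities for this sublattice. Dually there are at most
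$$|\Ext^1_G(Z_0,N)|\cdot|\Ext^1_G(Q',P_0)|$$
possibilities for $L/X$.

By Lemma \ref{induced} these four factors are at most $2^{\rk X_0}$, $2^{\rk P'}$, $2^{\rk Z_0}$ and $2^{\rk Q'}$, with one exception. If $r=3$, the base $2$ has to be replaced by $3$ for the linear one of $P',Q'$. As $1+(\log3-1)/\sqrt2<3/2$, the product is at most $2^{rn/2}$ in both cases.

Once the sublattice and the quotient are given, any two glue maps that define $L$ differ by an element of $\Hom_G(Z,\Q X/X)$. Summing the order of this group over all $X$ and $Z$ gives exactly $f(A;\dots,P',Q',\dots)$, of total rank $n-r$. Now $rn/2+E(n-r)=E(n)+r^2/4$ and $2^{9/4}<5$. By induction this class has at most $10n^2(4n)^{n-a-2}2^{E(n)}$ members. It is empty if $n-a<2$. Adding the two classes proves the proposition.
\eb

\subsection{The quantitative Jordan--Zassenhaus theorem}

\begin{theorem}\label{JZ}
A $\Q G$-module $V$ of dimension $n$ contains at most $2^{n^2/4+O(n\log n)}$ isomorphism classes of full lattices, uniformly in $G$.
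\end{theorem}

\bew
Write $V=V_0\oplus V_1\oplus\dots\oplus V_k$, where $V_1,\dots,V_k$ are the linear and hexagonal isotypic components. Every lattice is isomorphic to one counted by $f(A;B_1,\dots,B_k)$, where $A\le V_0$ and $B_i\le V_i$ run through representatives of the isomorphism classes. There are at most $2^n$ choices for the blocks.

Let $V_0=\bigoplus W_i$ with irreducible $W_i$ of dimension $m_i$, and let $a=\sum m_i$. Choose a sign character $\chi$ that maximises $e:=\sum_{i\in I}m_i$, where $I:=\{i\mid W_i\otimes\chi\mbox{ is heavy}\}$. No twist of a $W_i$ is hexagonal, so Proposition \ref{single} gives $\delta(A)\le e/6$ for all $A$.

Each $A$ is an iterated extension of lattices in the $W_i$. Twisting two lattices by $\chi$ does not change their extension group. By Proposition \ref{irred} and Theorem \ref{pair}, the logarithm of the number of classes of $A$ is therefore at most
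\begin{align*}
&O(n)+\frac16\sum_im_i^2+\frac12\sum_{i<j}m_im_j-\frac1{18}\sum_{\substack{i<j\\ i,j\in I}}m_im_j\\
&\qquad=O(n)+\frac{a^2}4-\frac{e^2}{36}-\frac1{12}\sum_im_i^2+\frac1{36}\sum_{i\in I}m_i^2\ \le\ O(n)+\frac{a^2}4-\frac{e^2}{36}.
\end{align*}
Proposition \ref{peel} contributes at most $\frac14(n^2-a^2)+\frac{e^2}{36}+n\log(4n)$. The sum is $n^2/4+O(n\log n)$.
\eb

\section{Bravais groups and maximal finite subgroups.}\label{brav}

We need the following result of Jaikin-Zapirain and Pyber.

\begin{theorem}\cite{JP}\label{JPthm}
There is an absolute constant $c$ such that, for every prime $p$, the group $\GL_k(\F_p)$ has at most $p^{cdk}$ conjugacy classes of irreducible subgroups generated by $d$ elements.
\end{theorem}

\begin{lemma}\label{rational}
There are at most $2^{O(dn\log 2n)}$ conjugacy classes of finite subgroups of $\GL_n(\Q)$ generated by $d$ elements.
\end{lemma}

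\bew
We count the rational representations with finite image of the free group of rank $d$. It suffices to show that at most $2^{O(dm\log2m)}$ of them are irreducible of degree $m$. Choose a prime $p$ with $2m<p\le4m$. It does not divide the order of the image. So the representation is determined by any simple summand of its reduction modulo $p$. This summand has dimension at most $m$ and an image of order at most $(2m)!$. By Theorem \ref{JPthm} there are at most $m\,p^{cdm}((2m)!)^d$ such modules.
\eb

\begin{lemma}\label{few}
Every finite group $G\le\GL_n(\Z)$ has a subgroup that is generated by at most $2\log n+1$ elements and has the same invariant quadratic forms as $G$.
\end{lemma}

\bew
Give the space of real quadratic forms a $G$-invariant inner product. Let $W$ be a subspace orthogonal to the invariant forms, and let $\pi$ be the orthogonal projection onto $W$. The mean of $\tr(\pi g)$ over $G$ is zero, and $\tr(\pi g)\ge2\dim(W\cap\ker(g-1))-\dim W$. So some $g$ fixes a subspace of $W$ of at most half the dimension. Start with the full orthogonal complement of the invariant forms, of dimension less than $n^2$, and repeat.
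\eb

\noindent\underline{Proof of Theorem \ref{main}.}\ 
{\bf Upper bounds.} The integral classes in the rational class of $G$ come from the $G$-lattices in $\Q^n$, and isomorphic lattices give the same class. So Theorem \ref{JZ} bounds $z_n$.

A Bravais group consists of all elements of $\GL_n(\Z)$ that preserve each of its invariant forms. It is therefore determined by the subgroup from Lemma \ref{few}. Lemma \ref{rational} now gives
$$\mu_n\le b_n\le2^{O(n\log^2n)}z_n.$$

\noindent
{\bf Lower bounds.} We use the centred orthogonal lattices, as in \cite{Sch74}. Let $k:=\lfloor n/2\rfloor$. There are $(2^{n-k}-1)^k\ge2^{n^2/4-O(n)}$ binary codes $\mathcal C$ with a generator matrix $(I_k\mid T)$ in which $T$ has no zero row. The lattice
$$L_{\mathcal C}:=\{x\in\Z^n\mid x\bmod2\in\mathcal C\}$$
is invariant under the group $D$ of all sign changes, and it meets the $i$-th axis in $2\Z e_i$.

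If two codes give the same integral class of $D$, then a monomial matrix maps one lattice onto the other. This matrix must be a signed permutation. So each class arises from at most $n!$ codes, and the rational class of $D$ contains at least $2^{n^2/4-O(n\log n)}$ integral classes. This proves the statement on $z_n$.

Choose $\lceil\log n\rceil$ elements of $D$ that have different sign patterns on the $n$ axes. Their centraliser in $\GL(L_{\mathcal C})$ is $D$. So a finite subgroup of $\GL_n(\Z)$ contains at most $((2n)!)^{\lceil\log n\rceil}=2^{O(n\log^2n)}$ groups from these classes. Each of these groups lies in some maximal finite subgroup. Hence $b_n\ge\mu_n\ge2^{n^2/4-O(n\log^2n)}$.
\eb

\end{document}
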